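\documentclass[12pt]{article}
\usepackage[top=3cm, bottom=3cm, left=2.55cm, right=2.55cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\surp}{\mathrm{sp}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}

\begin{document}
\title{\bf\Large MaxCut in graphs without small dense subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The surplus of a graph with $m$ edges is the amount by which its largest cut exceeds $m/2$. Alon, Krivelevich and Sudakov conjectured that every $K_{s,t}$-free graph with $m$ edges, where $t\ge s\ge2$, has surplus $\Omega(m^{3/4+1/(8s-4)})$. We disprove this for all large $s$. More generally, we show that for every $\epsilon>0$ there is a constant $D$ with the following property. For all large $m$ there is a graph with $m$ edges and surplus at most $m^{2/3+\epsilon}$ in which every subgraph on at most $m^{1/D}$ vertices has average degree less than $D$.

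It follows that the bound $\Omega(m^{3/4+\epsilon(H)})$, conjectured for $H$-free graphs by Alon, Bollob\'as, Krivelevich and Sudakov, fails for \emph{every} graph $H$ whose average degree exceeds an absolute constant, even if $H$ is bipartite and has large girth. The same construction applies to positive discrepancy, and there the exponent $2/3$ is best possible for bipartite $H$. The proof combines quadratic Gauss sums in characteristic two with a Boolean function whose degree is much smaller than its shortest certificate.

\medskip

\textbf{2020 Mathematics Subject Classification}: primary 05C35; secondary 05C50, 05D40

\textbf{Keywords}: MaxCut, $H$-free graph, bipartite graph, smallest eigenvalue, positive discrepancy
\end{abstract}

\section{Introduction}\label{SEC:Introduction}
The \emph{MaxCut} problem asks for the largest number $\mathrm{mc}(G)$ of edges that cross a bipartition of the vertices of a graph $G$. If $G$ has $m$ edges, then a random bipartition cuts $m/2$ of them on average, so the quantity of interest in extremal graph theory is the \emph{surplus} $\surp(G)=\mathrm{mc}(G)-m/2$. Edwards \cite{E1973,E1975} proved that $\surp(G)\ge(\sqrt{8m+1}-1)/8$, and odd cliques attain this bound.

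Forbidding a subgraph forces a larger surplus. For a graph $H$, write $\surp(m,H)$ for the minimum surplus of an $H$-free graph with $m$ edges. Building on work of Shearer \cite{She1992}, Alon \cite{A1996} showed that $\surp(m,K_3)=\Theta(m^{4/5})$. Random graphs of suitable density give upper bounds on $\surp(m,H)$ whose exponents decrease to $3/4$ as $H$ becomes denser, and much of the later work was guided by the following conjecture.

\begin{conjecture}[Alon, Bollob\'as, Krivelevich and Sudakov \cite{ABKS2003}]\label{ABKS}
Every graph $H$ has a constant $\epsilon(H)>0$ for which $\surp(m,H)=\Omega(m^{3/4+\epsilon(H)})$.
\end{conjecture}

The conjecture holds for many sparse graphs $H$, including all cycles \cite{AKS2005,BJS2024,GJS2023}. Deng, Hou, Lin and Zeng \cite{DHLZ2023} proved it whenever $H$ has a vertex whose deletion leaves a bipartite graph with Tur\'an number $O(n^{2-\gamma})$ for some $\gamma>2/5$. For arbitrary $H$, Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ2025} obtained a lower bound with an absolute exponent above $1/2$. This was improved by Janzer, Tomon and Yip \cite{JTY2026}, and then by Yip \cite{Y2026}, who showed that
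\begin{equation}\label{Yip}
\surp(m,K_r)\ge m^{0.614-o(1)}\qquad\text{for every fixed } r\ge3.
\end{equation}

Excluding a bipartite graph is far more restrictive than excluding a clique, since it forces every large subgraph to be polynomially sparse. For complete bipartite graphs there is a precise prediction.

\begin{conjecture}[Alon, Krivelevich and Sudakov \cite{AKS2005}]\label{Kst}
If $t\ge s\ge2$, then
\[
\surp(m,K_{s,t})=\Omega\left(m^{\frac34+\frac1{8s-4}}\right).
\]
\end{conjecture}

This was proved in \cite{AKS2005} for $s\in\{2,3\}$, and projective norm graphs show that the exponent could not be larger when $t>(s-1)!$. For $s\ge4$, the lower bounds come from \eqref{Yip} and from the estimate $\surp(m,K_{s,t})=\Omega(m^{1/2+3/(4s-2)})$ of Deng, Hou, Lin and Zeng \cite{DHLZ2023}.

In this paper we disprove Conjecture \ref{Kst}. In fact, we construct graphs with small surplus that avoid all dense graphs $H$ at once.

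\begin{theorem}\label{Main}
For every $\epsilon>0$ there is an integer $D=D(\epsilon)$ such that, for all sufficiently large $m$, some graph $G$ with $m$ edges satisfies
\[
\surp(G)\le m^{2/3+\epsilon},
\]
and every subgraph of $G$ on at most $m^{1/D}$ vertices has average degree less than $D$. In particular, $\surp(m,H)\le m^{2/3+\epsilon}$ for every graph $H$ of average degree at least $D$ and all sufficiently large $m$.
\end{theorem}
\noindent{\bf Remarks.}
\begin{itemize}
\item Conjecture \ref{Kst} fails for all $t\ge s\ge s_0$, where $s_0$ is an absolute constant.
\item Conjecture \ref{ABKS} fails for every $H$ of sufficiently large average degree. The failure depends neither on the cliques of $H$ nor on its chromatic number or short cycles. Some density assumption is necessary, by the positive results quoted above.
\item The proof gives $D\le\exp(O(\epsilon^{-4}))$ as $\epsilon\to0$.
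\end{itemize}

We deduce Theorem \ref{Main} from a spectral statement. Here $I$ is the identity matrix, $J$ is the all-ones matrix, and $X\succeq Y$ means that $X-Y$ is positive semidefinite.

\begin{theorem}\label{Spectral}
For every $\delta\in(0,1/4)$ there is an integer $D=D(\delta)$ with the following property. Let $\sigma\in\{-1,1\}$ and let $n$ be a sufficiently large power of $64$. Then there are an $n$-vertex graph $G$, with adjacency matrix $A$, and a number $p\in[n^{-\delta},1]$ such that
\begin{itemize}
\item[$(\mathrm{i})$] $\sigma(A-pJ)\succeq-n^{1/3+\delta}I$;
\item[$(\mathrm{ii})$] $|2e(G)-pn^2|\le n^{4/3+\delta}$;
\item[$(\mathrm{iii})$] every subgraph of $G$ on at most $n^{1/D}$ vertices has average degree less than $D$.
\end{itemize}
\end{theorem}
\noindent{\bf Remarks.}
\begin{itemize}
\item Properties $(\mathrm{ii})$ and $(\mathrm{iii})$ are shared by the random graph $G(n,p)$ when $p$ is a small negative power of $n$. Its smallest eigenvalue, however, is about $-2\sqrt{pn}$, while for $\sigma=1$ the smallest eigenvalue of our graph is at least $-n^{1/3+\delta}$.
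\item The case $\sigma=-1$ bounds the second eigenvalue. It yields a tight exponent for the positive discrepancy of graphs with a forbidden dense bipartite subgraph (Theorem \ref{Discrepancy}).
\end{itemize}

The construction has two parts. The algebraic part supplies a large family of $\pm1$ matrices of order $n$, each with smallest eigenvalue $-O(n^{1/3})$. They are built from the quadratic Gauss sums that also underlie the constructions of Denniston \cite{Den1969} and de Caen \cite{dC2000}. The family is closed under entrywise products only up to a quadratic sign. The combinatorial part supplies a Boolean matrix that has a short Fourier expansion and no large constant rectangle. It is obtained by iterating the sort function of Ambainis \cite{Amb2006}, whose iterates have degree $2^h$ but no certificate shorter than $3^h$; this separation appears in the work of O'Donnell, Sun, Tan, Wright and Zhao \cite{OSTWZ2014}. The use of iterated low-degree functions to build such matrices goes back to Nisan and Wigderson \cite{NW1995}, and we bound the rectangles by the method of G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ2016}. The main new point is that the signs of the Fourier coefficients can be made to follow exactly the quadratic sign of the algebraic part. The adjacency matrix then becomes a nonnegative combination of $J$ and of matrices with small negative eigenvalues. Small dense subgraphs are destroyed by a randomized product, in the spirit of Feige \cite{F1997} and of Alon and Szegedy \cite{AS1999}. We give full proofs of all these steps.

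Section \ref{Applications} derives Theorem \ref{Main} and further applications from Theorem \ref{Spectral}. Section \ref{Proof} contains the proof of Theorem \ref{Spectral}, and Section \ref{SEC:Remarks} discusses what remains open.

\medskip
\noindent{\bf Notations}: Graphs are finite and simple. We write $e(G)$ for the number of edges of $G$ and $G[S]$ for the subgraph induced by $S$. A graph is $d$-\emph{degenerate} if each of its subgraphs has minimum degree at most $d$. We put $[n]=\{1,\ldots,n\}$, and $\alpha\cdot\beta$ is the standard dot product on $\F_2^r$.

\section{Applications of Theorem \ref{Spectral}}\label{Applications}
Let $G$ be a graph given by Theorem \ref{Spectral}. Since $4/3+\delta<2-\delta$, property $(\mathrm{ii})$ gives
\begin{equation}\label{edges}
e(G)\ge n^{2-\delta}/4
\end{equation}
for large $n$. Now suppose that $\sigma=1$. Then $A\succeq-n^{1/3+\delta}I$ by $(\mathrm{i})$, and the same holds for the adjacency matrix $A'$ of any induced subgraph $G'$. The cut of $G'$ defined by a $\pm1$ vector $\mathbf x$ has $e(G')/2-\mathbf x^{\mathsf T}A'\mathbf x/4$ edges. Hence
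\begin{equation}\label{surplus}
\surp(G')\le n^{4/3+\delta}/4\qquad\text{for every induced subgraph $G'$ of $G$}.
\end{equation}
We will also use the inequality
\begin{equation}\label{exponent}
\frac{4/3+\delta}{2-\delta}<\frac23+\delta\qquad\text{for }0<\delta<\frac14.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{Main}]
We may assume that $\epsilon<1$. Put $\delta=\epsilon/4$, and let $n$ be the least power of $64$ with $n^{2-\delta}/4\ge m$. Then $\sqrt m\le n=O(m^{1/(2-\delta)})$. Apply Theorem \ref{Spectral} with $\sigma=1$, and call its constant $D_1$. By \eqref{edges}, the resulting graph has at least $m$ edges.

Delete vertices one at a time until at most $m$ edges remain. This leaves an induced subgraph with more than $m-n$ edges. Add fewer than $n$ disjoint edges on new vertices to obtain a graph $G$ with exactly $m$ edges. Each new edge raises the surplus by $1/2$. By \eqref{surplus} and \eqref{exponent},
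\[
\surp(G)\le n^{4/3+\delta}/4+n/2=O(m^{2/3+\delta}),
\]
which is at most $m^{2/3+\epsilon}$ for large $m$. Finally, $m^{1/(2D_1)}\le n^{1/D_1}$, so the claim about small subgraphs holds with $D=2D_1$.
\end{proof}

\subsection{$K_{s,t}$-free graphs and other dense forbidden graphs}
A graph without $K_{s,s}$ contains no $K_{s,t}$ with $t\ge s$, and $K_{s,s}$ has average degree $s$. Also, a graph without $K_{s,t}$ contains no $K_{s+t}$. Thus Theorem \ref{Main} and \eqref{Yip} give the following bounds, which refute Conjecture \ref{Kst}.

\begin{corollary}
For every $\epsilon>0$ there is an $s_0$ such that, for all fixed $t\ge s\ge s_0$ and all large $m$,
\[
m^{0.614-o(1)}\le\surp(m,K_{s,t})\le m^{2/3+\epsilon}.
\]
\end{corollary}

The choice $\epsilon=1/300$ in Theorem \ref{Main} confines Conjecture \ref{ABKS} to forbidden graphs of bounded degeneracy.

\begin{corollary}\label{Degeneracy}
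There is an absolute constant $D_0$ such that every graph $H$ which is not $D_0$-degenerate satisfies $\surp(m,H)\le m^{0.67}$ for all large $m$.
\end{corollary}
\noindent{\bf Remarks.} Corollary \ref{Degeneracy} covers almost all graphs $H$. It also covers all hypercubes of large dimension, and all $(D_0+1)$-regular bipartite graphs, however large their girth.

\subsection{Degenerate graphs}
Carlson, Kolla, Li, Mani, Sudakov and Trevisan \cite{CKL2021} conjectured that every $H$-free $d$-degenerate graph with $m$ edges has surplus $\Omega(m/\sqrt d)$. The sparse neighborhood bound of \cite{DHLZ2023} confirms this when $H$ has a vertex whose deletion leaves a graph with Tur\'an number $O(n^{3/2})$. It is false for every sufficiently dense $H$.

\begin{corollary}
For every $\epsilon>0$ there is a $D$ such that the following holds for each graph $H$ of average degree at least $D$. For all large $d$ there is an $H$-free $d$-degenerate graph $G$ with $e(G)>0$ and $\surp(G)\le e(G)/d^{2/3-\epsilon}$.
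\end{corollary}
\begin{proof}[\bf Proof]
Assume that $\epsilon<1/2$, and let $n$ be the largest power of $64$ with $n\le d$. Take $G$ from Theorem \ref{Spectral} with $\delta=\epsilon/4$ and $\sigma=1$. Then $G$ is $d$-degenerate, and it is $H$-free when $d$ is large. By \eqref{edges} and \eqref{surplus}, we have $\surp(G)\le e(G)/n^{2/3-2\delta}$. The result follows since $n>d/64$.
\end{proof}

\subsection{A tight exponent for positive discrepancy}
For an $n$-vertex graph $G$ with density $p_G=e(G)/\binom n2$, the \emph{positive discrepancy} is
\[
\disc^+(G)=\max_{S\subseteq V(G)}\left(e(G[S])-p_G\binom{|S|}2\right).
\]
It plays the same role for minimum bisection as the surplus does for MaxCut. We use the following result.

\begin{theorem}[Janzer, Tomon and Yip \cite{JTY2026}]\label{JTY}
For each $\eta>0$, every $n$-vertex graph of average degree $d$ with $1\le d\le(1/2-\eta)n$ has positive discrepancy $\Omega_\eta(nd^{1/3})$.
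\end{theorem}

Our construction shows that the resulting exponent cannot be improved by excluding a dense bipartite graph.

\begin{theorem}\label{Discrepancy}
For every $\epsilon>0$ there is a $D$ such that the following statements hold for each bipartite graph $H$ of average degree at least $D$.
\begin{itemize}
\item[$(\mathrm{i})$] For large $m$, every $H$-free graph with $m$ edges and average degree at least $1$ has positive discrepancy $\Omega(m^{2/3})$.
\item[$(\mathrm{ii})$] For infinitely many $m$, some such graph has positive discrepancy at most $m^{2/3+\epsilon}$.
\end{itemize}
\end{theorem}
\begin{proof}[\bf Proof]
$(\mathrm{i})$ By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST1954}, a large $H$-free graph on $n$ vertices has average degree $d\le n/3$. Theorem \ref{JTY} applies, and $nd^{1/3}\ge(nd)^{2/3}\ge m^{2/3}$.

$(\mathrm{ii})$ Assume that $\epsilon<1$. Take $G$ from Theorem \ref{Spectral} with $\delta=\epsilon/4$ and $\sigma=-1$, and put $\Lambda=n^{1/3+\delta}$. For large $n$, the graph $G$ is $H$-free. Property $(\mathrm{i})$ of that theorem gives $2e(G[S])\le p|S|^2+\Lambda|S|$ for every vertex set $S$, and property $(\mathrm{ii})$ gives $p_G\ge p-\Lambda/n$. Therefore
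\[
2e(G[S])-p_G|S|(|S|-1)\le(p-p_G)|S|^2+\Lambda|S|+|S|\le3\Lambda n.
\]
By \eqref{edges} and \eqref{exponent}, we get $\disc^+(G)=O(e(G)^{2/3+\delta})$, which suffices.
\end{proof}

\section{Proof of Theorem \ref{Spectral}}\label{Proof}
Let $\Omega_r=\F_2^r\times\F_2^r$. For $\alpha,\beta\in\F_2^r$ and $\omega=(y,z)\in\Omega_r$, put
\[
\chi_{\alpha,\beta}(\omega)=(-1)^{\alpha\cdot\beta+\alpha\cdot y+\beta\cdot z}.
\]
This is a character of $\Omega_r$ multiplied by the sign $(-1)^{\alpha\cdot\beta}$. We identify $\Omega_r\times\Omega_{r'}$ with $\Omega_{r+r'}$ by concatenating the $y$-parts and the $z$-parts. Then
\begin{equation}\label{concat}
\chi_{\alpha,\beta}(\omega)\,\chi_{\alpha',\beta'}(\omega')=\chi_{(\alpha,\alpha'),(\beta,\beta')}(\omega,\omega').
\end{equation}

Our first lemma turns these functions into matrices whose spectrum is small on one side.

\begin{lemma}\label{Gauss}
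Let $k\ge1$, $q=4^k$ and $\sigma\in\{-1,1\}$. There are a set $V$ of size $q^3$ and a symmetric map $\omega:V\times V\to\Omega_k$ such that, for all $\alpha,\beta\in\F_2^k$ with $\alpha\ne0$, the matrix
\[
M_{\alpha,\beta}=\big(\chi_{\alpha,\beta}(\omega(x,x'))\big)_{x,x'\in V}
\]
satisfies $\sigma M_{\alpha,\beta}\succeq-2qI$.
\end{lemma}
\begin{proof}[\bf Proof]
Let $F$ be the field of order $q$ and $F_0$ its subfield of order $2^k$. Let $\Tr$ and $\tr$ be their absolute traces, and write $\bar w=w^{2^k}$ for $w\in F$. Then $\Tr(w)=\tr(w+\bar w)$, so $\Tr$ vanishes on $F_0$. Put $\psi(w)=(-1)^{\Tr(w)}$, and note that $\psi(w^2)=\psi(w)$. Choose $\theta\in F$ and $\kappa\in F_0$ with
\[
\theta+\bar\theta=1\qquad\text{and}\qquad(-1)^{\tr(\kappa)}=\sigma.
\]
We regard $\alpha$ and $\beta$ as elements of $F_0$, written in two bases that are dual with respect to $\tr$. Thus $\tr(\alpha\beta)=\alpha\cdot\beta$.

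For $\bt=(t_1,t_2)\in F^2$, define
\[
\Phi_{\alpha,\beta}(\bt)=\alpha t_1t_2+(Pt_1)^2+(Rt_2)^2,\quad\text{where}\quad P=\alpha^2+\bar\theta\sqrt\alpha,\quad R=\theta\beta+\kappa\sqrt\alpha.
\]
Squares and square roots are additive in characteristic two, so $\Phi_{\alpha,\beta}(\bt)$ is additive in $(\alpha,\beta)$.

Let $V=F\times F^2$. For $x=(a,\bb)$ and $x'=(a',\bb')$ in $V$, set
\[
\bs(x,x')=
\begin{cases}
(\bb+\bb')/(a+a'),&\text{if }a\ne a',\\
\bb+\bb',&\text{if }a=a'.
\end{cases}
\]
By additivity, there is a unique pair $\omega(x,x')=(y,z)\in\Omega_k$ such that
\[
\Tr\big(\Phi_{\alpha,\beta}(\bs(x,x'))\big)=\alpha\cdot y+\beta\cdot z\qquad\text{for all }\alpha,\beta.
\]
The map $\omega$ is symmetric. From now on fix $\alpha\ne0$ and $\beta$, and write $\Phi=\Phi_{\alpha,\beta}$ and $M=M_{\alpha,\beta}$. Then
\begin{equation}\label{entries}
M(x,x')=(-1)^{\alpha\cdot\beta}\,\psi\big(\Phi(\bs(x,x'))\big).
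\end{equation}

Summing first over $t_1$, we find that
\[
\sum_{\bt\in F^2}\psi(\Phi(\bt))=\sum_{t_2\in F}\psi(Rt_2)\sum_{t_1\in F}\psi\big(t_1(\alpha t_2+P)\big)=q\,\psi(PR/\alpha).
\]
Moreover,
\[
PR/\alpha=\theta\alpha\beta+\kappa\alpha\sqrt\alpha+\theta\bar\theta\beta/\sqrt\alpha+\bar\theta\kappa.
\]
The two middle terms lie in $F_0$, so $\Tr(PR/\alpha)=\tr(\alpha\beta)+\tr(\kappa)$. Let $B(\bt,\bs)=\alpha(t_1s_2+t_2s_1)$, which is a nondegenerate bilinear form. Since $\Phi(\bt)+B(\bt,\bs)=\Phi(\bt+\bs)+\Phi(\bs)$, we obtain
\begin{equation}\label{GaussSum}
\sum_{\bt\in F^2}\psi\big(\Phi(\bt)+B(\bt,\bs)\big)=\sigma q\,(-1)^{\alpha\cdot\beta}\,\psi(\Phi(\bs))\qquad\text{for all }\bs\in F^2.
\end{equation}

Assign to each $x=(a,\bb)$ the real vector
\[
\mathbf w_x=\Big(q^{-1/2}\,\psi\big(a^2\Phi(\bt)+B(\bt,\bb)\big)\Big)_{\bt\in F^2},
\]
and let $\Gamma$ be the Gram matrix of these vectors. As $(a^2+a'^2)\Phi(\bt)=\Phi((a+a')\bt)$, we have
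\[
\Gamma(x,x')=\frac1q\sum_{\bt\in F^2}\psi\big(\Phi((a+a')\bt)+B(\bt,\bb+\bb')\big).
\]
If $a\ne a'$, replace $\bt$ by $\bt/(a+a')$. Then \eqref{entries} and \eqref{GaussSum} give $\Gamma(x,x')=\sigma M(x,x')$. If $a=a'$, then $\Gamma(x,x')$ is $q$ when $\bb=\bb'$ and $0$ otherwise. Consequently,
\[
\sigma M=\Gamma-qI+\sigma M',
\]
where $M'$ is the block diagonal matrix that agrees with $M$ when $a=a'$ and vanishes elsewhere. Each block of $M'$ has entries $(-1)^{\alpha\cdot\beta}\psi(\Phi(\bb+\bb'))$. Its eigenvectors are the characters $\bt\mapsto\psi(B(\bt,\bs))$ of $F^2$, and its eigenvalues are $\pm q$ by \eqref{GaussSum}. Since $\Gamma\succeq0$, we conclude that $\sigma M\succeq-2qI$.
\end{proof}

We next need a Boolean rule that can be assembled from the functions $\chi_{\alpha,\beta}$ with nonnegative coefficients. A \emph{positive kernel} of \emph{width} $r$ on a finite set $U$ is a function $f:U\times U\times\Omega_r\to\{-1,1\}$ together with a finite expansion
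\begin{equation}\label{kernel}
f(u,v;\omega)=\sum_jc_j\,\xi_j(u)\,\xi_j(v)\,\chi_{\alpha_j,\beta_j}(\omega),
\end{equation}
where $c_j>0$ and $\xi_j:U\to\{-1,1\}$. Its \emph{weight} is $\sum_jc_j$. A positive kernel is symmetric in $u$ and $v$. By \eqref{concat}, a product of positive kernels in disjoint variables is again a positive kernel; the widths add and the weights multiply.

\begin{lemma}\label{Kernel}
For every $C\ge1$ there are an integer $\rho\ge1$, a finite set $U$ and a positive kernel $g$ of width $\rho$ on $U$ with the following properties.
\begin{itemize}
\item[$(\mathrm{a})$] The weight of $g$ is at most $2^\rho$, and $\alpha_j\ne0$ in every term of its expansion.
\item[$(\mathrm{b})$] For every $\omega$, we have $\sum_{u,v\in U}g(u,v;\omega)=0$.
\item[$(\mathrm{c})$] For every $\omega$, if $g(u,v;\omega)=1$ for all $(u,v)\in X\times Y$, then $|X||Y|\le2^{-C\rho}|U|^2$.
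\end{itemize}
\end{lemma}
\begin{proof}[\bf Proof]
Let $h$ be the least integer with $(3/2)^h\ge2C$, and put $b=4h+2$ and $N=4^b$. We build positive kernels $f_0,\ldots,f_h$, where $f_i$ has width $r_i$ and is defined on a set $U_i$.

Let $U_0=\F_2^b\times\F_2^b$ and $r_0=b$. For $u=(u',u'')$ and $v=(v',v'')$, put
\[
f_0(u,v;(y,z))=(-1)^{(y+u'+v')\cdot(z+u''+v'')}.
\]
Summing first over $\beta$ verifies the identity
\[
f_0(u,v;(y,z))=2^{-b}\sum_{\alpha,\beta\in\F_2^b}(-1)^{\alpha\cdot(u'+v')+\beta\cdot(u''+v'')}\chi_{\alpha,\beta}(y,z).
\]
So $f_0$ is a positive kernel of weight $2^b$. For fixed $(y,z)$, the matrix $f_0(\cdot,\cdot;(y,z))$ is obtained from $\big((-1)^{u'\cdot v''+u''\cdot v'}\big)$ by changing the signs of some rows and columns. Hence it is a Hadamard matrix of order $N$.

The sort function, up to renaming its variables, is
\[
\varphi(s_0,s_1,t_0,t_1)=\frac12(s_0t_0+s_0t_1+s_1t_0-s_1t_1).
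\]
On $\{-1,1\}^4$ it equals $s_0t_0$ if $t_0=t_1$ and $s_1t_0$ otherwise, so it takes values in $\{-1,1\}$. Let $U_{i+1}=U_i^4$, with elements $u=(u_{10},u_{11},u_{20},u_{21})$, and let $r_{i+1}=2r_i+1$. For $\omega_1,\omega_2\in\Omega_{r_i}$ and $(y,z)\in\Omega_1$, define
\begin{equation}\label{recursion}
f_{i+1}\big(u,v;(\omega_1,\omega_2,(y,z))\big)=\frac12\sum_{\alpha,\beta\in\F_2}s_\alpha\,t_\beta\,\chi_{\alpha,\beta}(y,z),
\end{equation}
where
\[
s_\alpha=f_i(u_{1\alpha},v_{1\alpha};\omega_1)\qquad\text{and}\qquad t_\beta=f_i(u_{2\beta},v_{2\beta};\omega_2).
\]
The right side of \eqref{recursion} is $\varphi(s_0,(-1)^ys_1,t_0,(-1)^zt_1)$, so it takes values in $\{-1,1\}$. The negative coefficient of $\varphi$ has been absorbed into $\chi_{1,1}$. Each summand in \eqref{recursion} is a product of factors in the disjoint variables $\omega_1$, $\omega_2$ and $(y,z)$. By \eqref{concat}, $f_{i+1}$ is a positive kernel, and its weight is twice the square of the weight of $f_i$. By induction,
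\begin{equation}\label{width}
r_i=2^i(b+1)-1,\qquad\text{and $f_i$ has weight $2^{r_i}$}.
\end{equation}

Let $\varphi_0$ be the identity function of one variable, and let $\varphi_{i+1}$ be $\varphi$ applied to four copies of $\varphi_i$ on disjoint sets of variables. Put $\nu=4^h$, so that $U_h=U_0^\nu$. For every fixed $\omega$ there are Hadamard matrices $W_1,\ldots,W_\nu$ of order $N$ such that
\begin{equation}\label{lift}
f_h(u,v;\omega)=\varphi_h\big(W_1(u_1,v_1),\ldots,W_\nu(u_\nu,v_\nu)\big).
\end{equation}
Indeed, both $f_i$ and $-f_i$ have this form by induction on $i$, because
\[
-\varphi(s_0,s_1,t_0,t_1)=\varphi(-s_0,-s_1,t_0,t_1)
\]
and the negative of a Hadamard matrix is a Hadamard matrix.

\begin{claim}\label{certificate}
Fixing fewer than $3^i$ variables of $\varphi_i$ never makes it constant.
\end{claim}
\begin{proof}
First, $\varphi$ remains nonconstant when any two variables are fixed. If the free variables are $s_0,s_1$ or $t_0,t_1$, then negating both of them negates $\varphi$. If they are $s_\alpha,t_\beta$, then the monomial $s_\alpha t_\beta$ has coefficient $\pm1/2$ in the restricted function.

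The claim is trivial for $i=0$. If fewer than $3^{i+1}$ variables of $\varphi_{i+1}$ are fixed, then at least two of the four copies of $\varphi_i$ have fewer than $3^i$ fixed variables. By induction, two such copies can take all four pairs of values. Fixing the remaining variables of the other two copies arbitrarily, we see that $\varphi_{i+1}$ is not constant. This proves Claim \ref{certificate}.
\end{proof}

\begin{claim}\label{rectangle}
If $f_h(\cdot,\cdot;\omega)$ is constant on $X\times Y$, then $|X||Y|\le2^{-b3^h}|U_h|^2$.
\end{claim}
\begin{proof}
Assume that $X$ and $Y$ are nonempty, and let $(u,v)$ be uniformly distributed on $X\times Y$. For $S\subseteq[\nu]$, write $u_S=(u_i)_{i\in S}$. Call $S$ \emph{heavy} if some value of $(u_S,v_S)$ has probability at least $N^{-3|S|/2}$. The empty set is heavy. Fix a maximal heavy set $S$, and let $\mathcal E$ be the event that $(u_S,v_S)$ takes one particular value of this kind. Conditioned on $\mathcal E$, the variables $u$ and $v$ are still independent.

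Let $T\subseteq[\nu]\setminus S$ be nonempty, and let $\pi$ and $\pi'$ be the distributions of $u_T$ and $v_T$ conditioned on $\mathcal E$. Since $S\cup T$ is not heavy, we have $\|\pi\|_\infty\|\pi'\|_\infty\le N^{-3|T|/2}$. The tensor product of the matrices $W_i$ with $i\in T$ has operator norm $N^{|T|/2}$. Using $\|\pi\|_2^2\le\|\pi\|_\infty$ and the same bound for $\pi'$, we get
\[
\left|\E\left[\prod_{i\in T}W_i(u_i,v_i)\;\middle|\;\mathcal E\right]\right|\le N^{|T|/2}\|\pi\|_2\|\pi'\|_2\le N^{-|T|/4}=(2\nu)^{-|T|}.
\]
For any signs $(\zeta_i)_{i\notin S}$, expanding the product $\prod_{i\notin S}(1+\zeta_iW_i(u_i,v_i))/2$ now gives
\[
\PP\big(W_i(u_i,v_i)=\zeta_i\text{ for all }i\notin S\;\big|\;\mathcal E\big)\ge2^{|S|-\nu}\left(2-\left(1+\frac1{2\nu}\right)^{\nu}\right)>0.
\]
Thus, on $\mathcal E$, the arguments of $\varphi_h$ in \eqref{lift} indexed by $S$ are fixed, and the others take every possible combination of values. As $f_h$ is constant on $X\times Y$, Claim \ref{certificate} forces $|S|\ge3^h$.

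The event $\mathcal E$ contains at least $N^{-3|S|/2}|X||Y|$ pairs and at most $N^{2(\nu-|S|)}$ pairs. Hence
\[
|X||Y|\le N^{-|S|/2}N^{2\nu}\le2^{-b3^h}|U_h|^2,
\]
which proves Claim \ref{rectangle}.
\end{proof}

Finally, let $U=\F_2\times U_h$ and $\rho=r_h+1=2^h(b+1)$. For $u_0,v_0\in\F_2$ and $\omega_0\in\Omega_1$, define
\[
g\big((u_0,u),(v_0,v);(\omega_0,\omega)\big)=(-1)^{u_0+v_0}\,\chi_{1,0}(\omega_0)\,f_h(u,v;\omega).
\]
By \eqref{width}, this is a positive kernel of width $\rho$ and weight $2^{\rho-1}$. The first coordinate of every $\alpha_j$ is $1$, so $(\mathrm{a})$ holds. Summing over $u_0$ gives $(\mathrm{b})$. For $(\mathrm{c})$, split $X\times Y$ into four rectangles according to $u_0$ and $v_0$, and apply Claim \ref{rectangle} to each of them. This gives $|X||Y|\le2^{-b3^h}|U|^2$. Since $b3^h\ge2Cb2^h\ge C\rho$, the lemma follows.
\end{proof}

We can now combine the two lemmas.

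\begin{proof}[\bf Proof of Theorem \ref{Spectral}]
Apply Lemma \ref{Kernel} with $C=60/\delta$ to obtain $\rho$, $U$ and $g$. Put
\[
d=|U|+2\qquad\text{and}\qquad D=4d.
\]
These numbers depend only on $\delta$. Write $n=64^k$ with $k$ large, and let $V$ and $\omega$ be given by Lemma \ref{Gauss}, so that $|V|=n$ and $q=n^{1/3}$. Set $L=\lfloor\delta k/\rho\rfloor$ and $p=2^{-L}$. For large $k$ we have $\delta k/2\le L\rho\le\delta k$. Therefore
\begin{equation}\label{parameters}
p\ge n^{-\delta/6},\qquad2^{L\rho}\le n^{\delta/6},\qquad2^{-CL\rho}\le n^{-5}.
\end{equation}

Divide the first $L\rho$ of the $k$ coordinates into $L$ blocks of size $\rho$. Restricting both parts of $\omega(x,x')$ to the $\ell$th block gives an element $\omega_\ell(x,x')\in\Omega_\rho$. Choose \emph{labels} $u_\ell(x)\in U$, for $x\in V$ and $\ell\in[L]$, independently and uniformly at random, and write
\[
g_\ell(x,x')=g\big(u_\ell(x),u_\ell(x');\omega_\ell(x,x')\big).
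\]
Let $G$ be the graph on $V$ in which distinct $x$ and $x'$ are adjacent if and only if $g_\ell(x,x')=1$ for all $\ell\in[L]$. Let $A$ be its adjacency matrix, and put $\lambda=3n^{1/3+\delta/6}$.

\begin{claim}\label{eigenvalue}
For every choice of labels, $\sigma(A-pJ)\succeq-\lambda I$.
\end{claim}
\begin{proof}
Define $\widetilde A(x,x')=\prod_{\ell\in[L]}(1+g_\ell(x,x'))/2$ for all $x,x'\in V$. Then $\widetilde A-A$ is diagonal with entries in $\{0,1\}$, and
\[
\widetilde A(x,x')-p=p\sum_{\emptyset\ne S\subseteq[L]}\;\prod_{\ell\in S}g_\ell(x,x').
\]
Substitute the expansion \eqref{kernel} of $g$ and use \eqref{concat}, padding $\alpha$ and $\beta$ with zeros outside the blocks in $S$. This gives
\[
\widetilde A-pJ=\sum_jc_j\,\Delta_jM_{\alpha_j,\beta_j}\Delta_j,
\]
where $c_j>0$ and each $\Delta_j$ is a diagonal matrix with diagonal entries $\pm1$. By Lemma \ref{Kernel} $(\mathrm{a})$ and \eqref{parameters}, every $\alpha_j$ is nonzero and
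\[
\sum_jc_j\le p\,(1+2^\rho)^L\le2^{L\rho}\le n^{\delta/6}.
\]
Lemma \ref{Gauss} gives $\sigma\Delta_jM_{\alpha_j,\beta_j}\Delta_j\succeq-2n^{1/3}I$ for every $j$. Hence $\sigma(\widetilde A-pJ)\succeq-2n^{1/3+\delta/6}I$. Passing from $\widetilde A$ to $A$ changes each eigenvalue by at most $1$, and Claim \ref{eigenvalue} follows.
\end{proof}

\begin{claim}\label{count}
With probability at least $1/2$, we have $|2e(G)-pn^2|\le3\lambda n$.
\end{claim}
\begin{proof}
By Lemma \ref{Kernel} $(\mathrm{b})$, each pair of distinct vertices is an edge with probability exactly $p$. Let $Z=\sigma(2e(G)-pn^2)+\lambda n$. Applying Claim \ref{eigenvalue} to the all-ones vector shows that $Z\ge0$. Also, $\E Z\le\lambda n+pn\le2\lambda n$. By Markov's inequality, $Z\le4\lambda n$ with probability at least $1/2$, which proves Claim \ref{count}.
\end{proof}

It remains to exclude small dense subgraphs. For $x\in V$ and a $d$-element set $S\subseteq V\setminus\{x\}$, let $\pi(x,S)$ be the conditional probability that $x$ is adjacent to every vertex of $S$, given the labels of the vertices of $S$. This is a random variable that depends only on those labels.

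\begin{claim}\label{common}
With probability at least $1-1/n$, we have $\pi(x,S)\le n^{-3}$ for all such $x$ and $S$.
\end{claim}
\begin{proof}
Fix $x$ and $S$. For $\ell\in[L]$, let
\[
Y_\ell=\big\{v\in U:\ g\big(u_\ell(x'),v;\omega_\ell(x,x')\big)=1\text{ for all }x'\in S\big\}.
\]
The sets $Y_1,\ldots,Y_L$ are independent, and $\pi(x,S)=\prod_\ell(|Y_\ell|/|U|)$.

Fix $\ell$ and a set $Y\subseteq U$. For $x'\in S$, let $X_{x'}$ consist of those $u\in U$ with $g(u,v;\omega_\ell(x,x'))=1$ for all $v\in Y$. Lemma \ref{Kernel} $(\mathrm{c})$ holds for every value of $\omega$, so $|X_{x'}||Y|\le2^{-C\rho}|U|^2$. The event $Y_\ell=Y$ implies that $u_\ell(x')\in X_{x'}$ for all $x'\in S$. Thus
\[
\left(\frac{|Y|}{|U|}\right)^d\PP(Y_\ell=Y)\le\prod_{x'\in S}\frac{|X_{x'}||Y|}{|U|^2}\le2^{-C\rho d}.
\]
Sum over the $2^{|U|}$ sets $Y$ and multiply over $\ell$. By \eqref{parameters},
\[
\E\big[\pi(x,S)^d\big]\le2^{|U|L}\,2^{-CL\rho d}\le n^{|U|-5d}.
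\]
Markov's inequality gives $\PP(\pi(x,S)>n^{-3})\le n^{|U|-2d}$. There are at most $n^{d+1}$ pairs $(x,S)$, and $|U|+1-d=-1$. A union bound proves Claim \ref{common}.
\end{proof}

\begin{claim}\label{sparse}
With probability $1-o(1)$, every subgraph of $G$ on at most $n^{1/D}$ vertices has average degree less than $D$.
\end{claim}
\begin{proof}
A graph of average degree at least $D=4d$ has a bipartite subgraph of average degree at least $2d$, and hence a bipartite subgraph of minimum degree at least $d$. So if the conclusion fails, there are disjoint sets $S,T\subseteq V$ with
\[
1\le|S|\le|T|=t\le n^{1/D},
\]
and $d$-element sets $S_x\subseteq S$ for $x\in T$, such that each $x\in T$ is adjacent to all of $S_x$. For a given $t$, the number of choices of $S$, $T$ and the sets $S_x$ is at most $n^{2t}t^{dt}\le n^{9t/4}$.

Fix one such choice and condition on the labels of the vertices of $S$. The events that $x$ is adjacent to all of $S_x$, for $x\in T$, are now independent and have probabilities $\pi(x,S_x)$. Therefore, the probability that all these events occur and that $\pi(x,S_x)\le n^{-3}$ for all $x\in T$ is at most $n^{-3t}$. Together with Claim \ref{common}, this bounds the probability of failure by
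\[
\frac1n+\sum_{t\ge1}n^{-3t/4}=o(1),
\]
which proves Claim \ref{sparse}.
\end{proof}

For large $n$, some choice of labels satisfies the conclusions of Claims \ref{eigenvalue}, \ref{count} and \ref{sparse} simultaneously. Since $p\ge n^{-\delta}$ and $3\lambda\le n^{1/3+\delta}$, the corresponding graph has properties $(\mathrm{i})$, $(\mathrm{ii})$ and $(\mathrm{iii})$. This completes the proof of Theorem \ref{Spectral}.
\end{proof}

In this proof $(3/2)^h=O(1/\delta)$ and $|U|=2\cdot4^{b4^h}$. Since $\log4/\log(3/2)<4$, we have $\log D=O(h4^h)=O(\delta^{-4})$, as stated after Theorem \ref{Main}.

\section{Concluding remarks}\label{SEC:Remarks}
We have shown that every graph $H$ of large average degree satisfies $\surp(m,H)\le m^{2/3+\epsilon}$. We have not determined the correct exponent. A gap remains between this bound and the lower bound \eqref{Yip}, although Theorem \ref{Discrepancy} shows that there is no such gap for positive discrepancy.

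Our method cannot go below $2/3$, because Lemma \ref{Gauss} is optimal up to a constant factor. To see this, let $k\ge2$, and suppose that $M_{\alpha,\beta}\succeq-\lambda I$ for all $\alpha\ne0$, for some symmetric map $\omega$ on an $n$-element set. Let $e_1,e_2$ be two standard basis vectors. The entrywise product of $M_{e_1,0}$, $M_{e_2,e_1}$ and $M_{e_1+e_2,e_1}$ is $-J$. Add $\lambda I$ to each of the three matrices. By the Schur product theorem, their entrywise product is then positive semidefinite. Its off-diagonal entries are $-1$ and its diagonal entries are at most $(\lambda+1)^3$. Summing all entries gives $(\lambda+1)^3\ge n-1$.

The constant $D_0$ in Corollary \ref{Degeneracy} is enormous, and our result says nothing about small forbidden graphs. In particular, it does not decide Conjecture \ref{Kst} for $s=4$ or Conjecture \ref{ABKS} for $K_4$. In both cases the bounds of \cite{DHLZ2023,GJS2023} give the exponent $5/7$. It would be interesting to find the least $s$ for which Conjecture \ref{Kst} fails, and to know whether Conjecture \ref{ABKS} holds for all $2$-degenerate graphs.

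\begin{thebibliography}{99}

\bibitem{A1996} N. Alon, Bipartite subgraphs, \emph{Combinatorica} 16 (1996), 301--311.

\bibitem{ABKS2003} N. Alon, B. Bollob\'as, M. Krivelevich and B. Sudakov, Maximum cuts and judicious partitions in graphs without short cycles, \emph{J. Combin. Theory Ser. B} 88 (2003), 329--346.

\bibitem{AKS2005} N. Alon, M. Krivelevich and B. Sudakov, MaxCut in $H$-free graphs, \emph{Combin. Probab. Comput.} 14 (2005), 629--647.

\bibitem{AS1999} N. Alon and M. Szegedy, Large sets of nearly orthogonal vectors, \emph{Graphs Combin.} 15 (1999), 1--4.

\bibitem{Amb2006} A. Ambainis, Polynomial degree vs. quantum query complexity, \emph{J. Comput. System Sci.} 72 (2006), 220--238.

\bibitem{BJS2024} I. Balla, O. Janzer and B. Sudakov, On MaxCut and the Lov\'asz theta function, \emph{Proc. Amer. Math. Soc.} 152 (2024), 1871--1879.

\bibitem{CKL2021} C. Carlson, A. Kolla, R. Li, N. Mani, B. Sudakov and L. Trevisan, Lower bounds for Max-Cut in $H$-free graphs via semidefinite programming, \emph{SIAM J. Discrete Math.} 35 (2021), 1557--1568.

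\bibitem{dC2000} D. de Caen, Large equiangular sets of lines in Euclidean space, \emph{Electron. J. Combin.} 7 (2000), R55.

\bibitem{DHLZ2023} J. Deng, J. Hou, S. Lin and Q. Zeng, MaxCut in graphs with sparse neighborhoods, arXiv preprint, 2023.

\bibitem{Den1969} R. H. F. Denniston, Some maximal arcs in finite projective planes, \emph{J. Combin. Theory} 6 (1969), 317--319.

\bibitem{E1973} C. S. Edwards, Some extremal properties of bipartite subgraphs, \emph{Canad. J. Math.} 25 (1973), 475--485.

\bibitem{E1975} C. S. Edwards, An improved lower bound for the number of edges in a largest bipartite subgraph, in: \emph{Recent Advances in Graph Theory}, Academia, Prague, 1975, 167--181.

\bibitem{F1997} U. Feige, Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function, \emph{Combinatorica} 17 (1997), 79--90.

\bibitem{GJS2023} S. Glock, O. Janzer and B. Sudakov, New results for MaxCut in $H$-free graphs, \emph{J. London Math. Soc.} 108 (2023), 441--481.

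\bibitem{GLMWZ2016} M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman, Rectangles are nonnegative juntas, \emph{SIAM J. Comput.} 45 (2016), 1835--1869.

\bibitem{JTY2026} O. Janzer, I. Tomon and F. Yip, Tight bounds for positive discrepancy via eigenvalues, arXiv:2609.37961.

\bibitem{JMTZ2025} Z. Jin, A. Milojevi\'c, I. Tomon and S. Zhang, From small eigenvalues to large cuts, and Chowla's cosine problem, arXiv:2509.03490.

\bibitem{KST1954} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{NW1995} N. Nisan and A. Wigderson, On rank vs. communication complexity, \emph{Combinatorica} 15 (1995), 557--565.

\bibitem{OSTWZ2014} R. O'Donnell, X. Sun, L.-Y. Tan, J. Wright and Y. Zhao, A composition theorem for parity kill number, in: \emph{Proc. 29th IEEE Conference on Computational Complexity}, 2014, 144--154.

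\bibitem{She1992} J. B. Shearer, A note on bipartite subgraphs of triangle-free graphs, \emph{Random Structures Algorithms} 3 (1992), 223--226.

\bibitem{Y2026} F. Yip, Lower bounds for the magnitude of the minimum eigenvalue of graphs with applications to MaxCut and Chowla's cosine problem, arXiv:2610.01657.

\end{thebibliography}
\end{document}
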